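\documentclass[12pt,oneside,final]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thr}{Theorem}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\newcommand{\tu}{\tilde u}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cn}{\mathbb{C}^n}

\title[Donaldson's Calabi--Yau equation]{Smoothing and a priori estimates for Donaldson's Calabi--Yau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q60, 32W20, 53D05, 35B45}
\keywords{Calabi--Yau equation, almost complex manifold, taming symplectic form, smoothing, Lelong number}

\begin{document}

\begin{abstract}
We prove Donaldson's conjectured estimates for the Calabi--Yau equation on a symplectic four-manifold for all data with a circle symmetry, and for all volume forms near a K\"ahler structure. In every higher dimension the analogous conjecture is false. The diameter and the Sobolev constant of solutions are nevertheless always bounded. The estimates rest on a uniform smoothing theorem for the part of a solution which has no potential.
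\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $2n\geq4$. A symplectic form $\Omega$ tames an almost complex structure $J$ if $\Omega(V,JV)>0$ for $V\neq0$, and it is compatible with $J$ if it is also $J$-invariant. By \emph{data} we mean a smooth triple $(J,\Omega,\sigma)$, where $\Omega$ tames $J$ and $\sigma$ is a volume form with $\int\sigma=\int\Omega^n$. A \emph{solution} is a smooth $2$-form $\omega$ such that
\begin{equation}\label{CY}
\left\{
\begin{array}{l}
\omega\hbox{ is symplectic and compatible with }J\\
{}[\omega]=[\Omega]\hbox{ in }H^2(M,\R)\\
\omega^n=\sigma .
\end{array}
\right.
\end{equation}
We say that \emph{the a priori estimates hold} for a family of data if, whenever a sequence in the family converges in $\mathcal C^\infty$ to some data, every corresponding sequence of solutions is bounded in $\mathcal C^\infty$. This is what the continuity method requires.

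Where convolution is not available, smoothing and a priori estimates are closely linked. Pli\'s derived Richberg type theorems on almost complex manifolds \cite{p2} and for $m$-subharmonic functions \cite{p3} from estimates for the Dirichlet problem. For the Monge--Amp\`ere equation whose unknown is a function, estimates are now known for every $J$ (see \cite{p1,ctw}). Equation (\ref{CY}) is harder, because $\omega-\Omega$ has no potential, even locally. Donaldson \cite{d} conjectured that for $n=2$ the a priori estimates hold for all data. Tosatti, Weinkove and Yau \cite{twy} studied the question in every dimension. They reduced it to a bound for one function and settled it under a positive curvature assumption; Guo and Phong \cite{gp} weakened the bound that is needed. Weinkove \cite{w} treated the case where the Nijenhuis tensor is small in terms of $\sigma$. Symmetric data were treated on the Kodaira--Thurston manifold and on other torus bundles \cite{tw2,flsv,bfv}.

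We prove four results about (\ref{CY}).

\begin{thr}\label{circle}
Let $n=2$ and fix a nontrivial smooth circle action on $M$. Then the a priori estimates hold for the family of all invariant data.
\end{thr}

\begin{thr}\label{near}
Every K\"ahler structure on $M$ has a $\mathcal C^\infty$ neighbourhood $\mathcal U$ such that the a priori estimates hold for the family of all data with $(J,\Omega)\in\mathcal U$ and arbitrary $\sigma$.
\end{thr}

\begin{thr}\label{false}
For every $n\geq3$ there are a closed symplectic manifold $(M^{2n},\Omega)$, data $(J_\varepsilon,\Omega,\sigma_\varepsilon)$ depending smoothly on $\varepsilon\in[0,\delta]$, and solutions $\omega_\varepsilon$ for $\varepsilon>0$, such that $\sup|\omega_\varepsilon|\to\infty$ as $\varepsilon\to0$.
\end{thr}

\begin{thr}\label{sob}
Let $2<q<4n/(2n-1)$. For arbitrary data, every solution satisfies ${\rm diam}(M,\omega)\leq C$ and
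$$\|\eta\|_{L^q(\sigma)}^2\leq C\int(|d\eta|_\omega^2+\eta^2)\,\sigma\quad\hbox{for }\eta\in\mathcal C^\infty(M),$$
where $C$ depends only on $q$, $J$, $\Omega$ and $\sup|\log(\sigma/\Omega^n)|$.
\end{thr}

For diameter bounds in the K\"ahler case see \cite{gpss}. We argue in the direction opposite to \cite{p2,p3}: we first prove a smoothing theorem and then deduce estimates from it. It says that $\omega-\Omega$ has a potential up to a remainder which can be smoothed uniformly, at a rate independent of $\omega$.

\begin{thr}\label{pot}
Every solution can be written as $\omega=\Omega+dd^c\varphi+db$, with a smooth function $\varphi\leq0$ and a smooth $1$-form $b$, so that:

(i) $\int e^{-c\varphi}\sigma\leq C$ and $\|\varphi\|_\infty\leq C\big(\log(2+\|\omega\|_\infty)\big)^{n/(n+1)}$;

(ii) for every $\delta>0$ there is a smooth $1$-form $b'$ with $\|b-b'\|_\infty\leq\delta$ and $\|b'\|_{\mathcal C^2}\leq C(\delta)$;

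(iii) $\|b\|_\infty$ is bounded by a number which depends only on $(J,\Omega)$ and tends to $0$ as $(J,\Omega)$ tends to a K\"ahler structure.

The positive constants $c$, $C$, $C(\delta)$ depend only on $J$, $\Omega$ and $\sup\sigma/\Omega^n$.
\end{thr}

Decompositions of this shape go back to \cite{w}, and non-local potentials were developed in \cite{twzz}. The new point is the pointwise control of $b$, which comes from a cancellation forced by the antilinearity of the Nijenhuis tensor.

Donaldson's continuity argument turns the estimates into an existence theorem.

\begin{crl}\label{ex}
Let $n=2$ and $b^+(M)=1$. Then (\ref{CY}) has a unique solution if the data are invariant under a nontrivial circle action. It has a unique solution for every $\sigma$ if $(J,\Omega)$ is close enough to a K\"ahler structure.
\end{crl}

We do not settle Donaldson's conjecture for general four-dimensional data. Proposition \ref{current} shows that any failure produces a positive pluriharmonic current which is not closed, and Theorem \ref{false} shows that a proof has to use the dimension. The preprint \cite{wzz} announces an existence theorem for a Monge--Amp\`ere equation with non-local potentials on almost K\"ahler surfaces; we neither use nor assess it.

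\section{Proof of Theorem \ref{pot}}

We put $J\alpha=-\alpha\circ J$ for $1$-forms and $d^cf=Jdf$. A real $2$-form splits as $\kappa=\kappa^{1,1}+\kappa^-$ into its $J$-invariant and anti-invariant parts. Let $\beta=\Omega^{1,1}$. Norms, balls and the volume form $dV$ refer to $g=\beta(\cdot,J\cdot)$ unless another metric is indicated. For a positive $(1,1)$-form $\gamma$ let $\Lambda_\gamma\kappa=n\kappa\wedge\gamma^{n-1}/\gamma^n$, and put
$$u=\Lambda_\beta\omega,\qquad\tu=\Lambda_\omega\beta=\Lambda_\omega\Omega .$$
Positive constants $c$, $C$ do not depend on $\omega$ and are uniform along convergent sequences of data. In Lemmas \ref{cancel} and \ref{decomp} they do not depend on $\sigma$ either.

Let $N(X,Y)=[JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]$ be the Nijenhuis tensor. It satisfies $N(JX,Y)=-JN(X,Y)$, and a direct computation gives
\begin{equation}\label{theta}
(dd^cf)^-=\Theta(df),\quad\hbox{where }\ \Theta(\xi)(X,Y)=-\tfrac12\xi(JN(X,Y)).
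\end{equation}
If $\tau$ is a real $2$-form with $\tau^{1,1}\geq0$ and $S$ is a product of $n-j$ semipositive $(1,1)$-forms, then
\begin{equation}\label{tame}
\tau^j\wedge S\geq(\tau^{1,1})^j\wedge S
\end{equation}
(compare \cite{de}). Indeed, write $\tau^-=\theta+\bar\theta$ with $\theta$ of type $(2,0)$. The difference of the two sides is a positive combination of the nonnegative forms $\theta^k\wedge\bar\theta^k\wedge(\tau^{1,1})^{j-2k}\wedge S$. In particular
\begin{equation}\label{mass}
\int u\,\beta^n\leq\int(\Omega+\omega)^n=2^n\int\Omega^n,\qquad\int\tu\,\sigma=n\int\Omega^n.
\end{equation}

Let $\mu=u\,dV$ and $\nu(x,r)=r^{2-2n}\mu(B(x,r))$. Near a point $x$ we use normal coordinates $z\in\cn$, identifying $T_xM$ unitarily with $\cn$. Then $J=J_0+O(|z|)$, where the subscript $0$ marks standard objects on $\cn$. We fix a smooth function $0\leq\chi\leq1$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$.

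The first inequality of the next lemma is a form of Lelong's monotonicity (compare \cite{tw1}). The second is the cancellation: its integrand has size $|z|^{2-2n}$, which is not integrable against $\mu$ with a uniform bound.

\begin{lm}\label{cancel}
There is $R_0>0$ such that
\begin{equation}\label{mono}
\nu(x,r)\leq C\nu(x,R)\leq C\quad\hbox{for }0<r\leq R\leq4R_0,
\end{equation}
and for every holomorphic quadratic form $q$ on $\cn$ and $R\leq R_0$
\begin{equation}\label{canc}
\Big|\int\frac{\overline{q(z)}}{|z|^{2n}}\,\chi(|z|^2/R^2)\,d\mu\Big|\leq C\|q\|\,\nu(x,4R).
\end{equation}
\end{lm}

\textit{Proof:} The endomorphism $I=\frac12({\rm Id}-JJ_0)={\rm Id}+O(|z|)$ satisfies $IJ_0=JI$. Thus $\omega(I\cdot,I\cdot)=\frac i2\sum h_{jk}\,dz_j\wedge d\bar z_k$ with $(h_{jk})>0$, and this form differs from $\omega$ by $O(|z|u)$. Put
$$s=|z|^2,\qquad t=\sum h_{jj}=(1+O(|z|))u,\qquad e=s^{-1}\sum h_{jk}z_j\bar z_k\in[0,t].$$
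Let $G=\overline{p(z)}F(s)$, where $p$ is a holomorphic polynomial and $F$ is smooth with small support. By Stokes' theorem
$$\int d\Big(G\sum z_kd\bar z_k\Big)\wedge\omega\wedge\beta_0^{n-2}=0.$$
The standard $(1,1)$-part of the first factor has coefficients $P_{jk}=G\delta_{jk}+\bar pF'\bar z_jz_k$. Its product with $(h_{jk})$ and $\beta_0^{n-2}$ is a constant times ${\rm tr}P\,{\rm tr}\,h-{\rm tr}(Ph)$. Hence, with Lebesgue measure,
\begin{equation}\label{stokes}
\Big|\int\bar p\,\big[(n-1)Ft+sF'(t-e)\big]\Big|\leq C\int(|z||G|+|z|^2|dG|)\,d\mu .
\end{equation}

First take $p=1$ and $F=(s+r^2)^{1-n}\chi(s/R^2)$ with $r\leq R$. On $\{|z|\leq R\}$ the bracket equals $(n-1)(s+r^2)^{-n}(r^2t+se)$, and elsewhere it is $O(R^{2-2n}u)$. Let $\nu^*=\sup_{\rho\leq2R}\nu(x,\rho)$, which is finite. Summation over dyadic annuli gives
\begin{equation}\label{err}
\int_{B(x,2R)}|z|^{3-2n}d\mu\leq CR\nu^*.
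\end{equation}
Therefore
$$\nu(x,r)+\int_{|z|<R}\frac{se}{(s+r^2)^n}\leq C\nu(x,2R)+CR\nu^*.$$
For small $R$ this implies $\nu^*\leq C\nu(x,2R)$, which together with (\ref{mass}) proves (\ref{mono}). Letting $r\to0$ we also get
\begin{equation}\label{radial}
\int_{|z|<R}|z|^{2-2n}e\leq C\nu(x,2R).
\end{equation}

Now take $p=q$ and $F=s^{-n}\chi(s/R^2)(1-\chi(s/r^2))$ with $2r<R$. The bracket equals $F\cdot(ne-t)$, up to terms of size $|z|^{-2n}u$ on the annuli $r\leq|z|\leq2r$ and $R\leq|z|\leq2R$. By (\ref{mono}) and (\ref{stokes})--(\ref{radial}) we get $|\int\bar qFt|\leq C\|q\|\nu(x,4R)$. Let $r\to0$ and use (\ref{err}) to replace the density $t$ by $\mu$. $\;\Box$

\begin{lm}\label{decomp}
There is a decomposition $\omega=\Omega+dd^c\varphi+db$ with $\varphi\leq0$ which satisfies (iii) of Theorem \ref{pot} and
\begin{equation}\label{phi}
\Big|\varphi(x)+c_n\int_0^{R_0}\nu(x,\rho)\frac{d\rho}\rho\Big|\leq C,
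\end{equation}
where $c_n>0$ depends only on $n$. Moreover, for $R\leq R_0$ there are smooth forms $b_R$ with
\begin{equation}\label{bR}
\|b-b_R\|_\infty\leq C\sup_x\nu(x,4R),\qquad\|b_R\|_{\mathcal C^2}\leq C(R).
\end{equation}
\end{lm}

\textit{Proof:} We use the following standard fact. The kernel of a classical pseudodifferential operator of order $-2$ is smooth off the diagonal. Since $2n>3$, near the diagonal it equals $k_x(z)+O(|z|^{3-2n})$, where $k_x(-z)$ is the inverse Fourier transform of the principal symbol at $x$. The operators below depend continuously on $(J,\Omega)$, so these expansions are uniform.

The operator $f\mapsto\Lambda_\beta dd^cf+\int f\,dV$ is elliptic of index zero, and it is injective by the maximum principle. Its inverse $P$ has principal symbol $-|\xi|^{-2}$, so its kernel is a negative multiple of $|z|^{2-2n}$ plus $O(|z|^{3-2n})$. By (\ref{mono}) and (\ref{err}), the function $Pu$ satisfies (\ref{phi}). We put $\varphi=Pu-C\leq0$. It is bounded in $L^1$.

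The form $\kappa=\omega-\Omega-dd^c\varphi$ is exact, $\Lambda_\beta\kappa$ is constant, and
$$\kappa^-=-\Omega^--\Theta(d\varphi).$$
Let $b$ be the coexact $1$-form with $db=\kappa$. Since $\omega$ and $\varphi$ are bounded in $L^1$, the form $b$ is bounded in a Sobolev space of negative order. Consider the operator
$$Eb=dd^*b-d^c(\Lambda_\beta db)+2d^*\big((db)^-\big).$$
Its principal symbol is $|\xi|^2{\rm Id}$, because $2(\xi\wedge b)^-=\xi\wedge b-J\xi\wedge Jb$ and so
$$\langle\xi,b\rangle\xi+\langle J\xi,b\rangle J\xi+2\iota_\xi(\xi\wedge b)^-=|\xi|^2b.$$
For our form $Eb=2d^*\kappa^-$. Applying a parametrix $E'$ of $E$ we obtain
$$b=Qu+b_0,\qquad Q=-2E'd^*\Theta\,dP,$$
with $b_0$ bounded in $\mathcal C^\infty$.

The operator $Q$ has order $-2$ and principal symbol $2p_x(\xi)/|\xi|^4$, where $p_x(\xi)=\iota_\xi\Theta(\xi)$. Identifying vectors with covectors, we have
$$p_x(V)(Y)=-\tfrac12g(V,JN(V,Y)),\quad\hbox{and hence}\quad p_x(JV)=-p_x(V).$$
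So every component of $p_x$ is the real part of a holomorphic quadratic form. In particular it is harmonic, and the inverse Fourier transform of $p_x(\xi)/|\xi|^4$ is a constant multiple of $p_x(z)/|z|^{2n}$ (see \cite[Ch.~III, \S3.3]{s}). Let $K$ be the kernel of $Q$ and define
$$b_R(x)=b_0(x)+\int\big(1-\chi({\rm dist}(x,y)^2/R^2)\big)K(x,y)\,d\mu(y).$$
Then (\ref{bR}) follows from (\ref{canc}), (\ref{err}) and (\ref{mono}). With $R=R_0$ it gives $\|b\|_\infty\leq C$.

Finally, let a sequence of pairs $(J,\Omega)$ tend to a K\"ahler structure, with arbitrary $\sigma$ and $\omega$. Then $\Theta$ and $\Omega^-$ tend to $0$ in $\mathcal C^\infty$. So $Q\to0$ as a pseudodifferential operator, and the estimate above gives $\|Qu\|_\infty\to0$. A subsequence of the forms $b$ therefore converges uniformly to a smooth coexact form $b_\infty$, with $(db_\infty)^-=0$ and with constant trace of $db_\infty$. Integration on the limiting K\"ahler manifold shows that the trace vanishes. Thus $db_\infty$ is a primitive $(1,1)$-form and
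$$\|db_\infty\|_{L^2}^2=-c\int db_\infty\wedge db_\infty\wedge\Omega^{n-2}=0 .$$
Hence $b_\infty=0$, which proves (iii). $\;\Box$

So far we have not used the equation $\omega^n=\sigma$. It prevents concentration of $\mu$.

\begin{lm}\label{decay}
For small $r$ we have $\nu(x,r)\leq C|\log r|^{-1/(n+1)}$.
\end{lm}

\textit{Proof:} Let $L=|\log r|$ and $\varrho=(|z|^2+r^2)^{1/2}$. We use $f=\log\varrho+B\varrho$, a smooth version of Chirka's function (see \cite{ir}). Since $J-J_0=O(|z|)$, we have $dd^cf=dd_0^cf+O(\varrho^{-1}+B)$ and
$$(dd^cf)^{1,1}\geq\big(cr^2\varrho^{-4}+cB\varrho^{-1}-C\varrho^{-1}-CB\big)\beta .$$
Fix $B$ large and then $R_1$ small, so that for $\varrho\leq3R_1$ we have $f\leq0$ and $(dd^cf)^{1,1}\geq(cr^2\varrho^{-4}+\varrho^{-1})\beta$. For $r\leq R_1$ put
$$\ell=\chi(|z|^2/R_1^2)f,\qquad\tau=\Omega+\varepsilon dd^c\ell,\qquad h=\tau^{1,1}.$$
Let $\varepsilon\leq\varepsilon_0$, a small constant. Then $h\geq\beta/2$ on $M$ and $h\geq(1+\varepsilon/\varrho)\beta$ on $B(x,R_1)$. By (\ref{theta}) this gives $|\tau^-|_h\leq C$. By (\ref{tame}), $\tau^n>0$ on $M$ and
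\begin{equation}\label{low}
\tau^n\geq c\varepsilon^nr^{-2n}dV\quad\hbox{on }B(x,r).
\end{equation}
On $B(x,R_1)$ we have $\tau^n\leq\varepsilon^n(dd_0^c\log\varrho)^n+C\varrho^{1-2n}dV$. The measure $(dd^c_0\log\varrho)^n$ has bounded mass and $-\ell\leq|\log\varrho|\leq L$. Hence
\begin{equation}\label{up}
\int(-\ell)\tau^n\leq C\varepsilon^nL+C.
\end{equation}

Put $w=\varphi-\varepsilon\ell$, $\gamma=h+\omega$ and $S=\sum_{j=0}^{n-1}\tau^j\wedge\omega^{n-1-j}$. The form $S$ is closed and $|S|_\gamma\leq C$. By (\ref{tame}), $dw\wedge d^cw\wedge S\geq c|dw|_\gamma^2\gamma^n$. Since $\omega-\tau=d(d^cw+b)$, we obtain
$$\int w(\omega^n-\tau^n)=-\int dw\wedge(d^cw+b)\wedge S\leq C\int|b|_\gamma^2\gamma^n\leq C\int(\tau+\omega)^n\leq C.$$
Here we used $\|b\|_\infty\leq C$ and $\gamma\geq\beta/2$. Also $\int(-w)\omega^n\leq\int(-\varphi)\sigma\leq C$. With (\ref{up}) this gives
$$\int(-\varphi)\tau^n\leq C+C\varepsilon^{n+1}L.$$
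If $y\in B(x,r)$ and $2r\leq\rho\leq R_0$, then $\nu(y,\rho)\geq c\nu(x,r)$ by (\ref{mono}). So (\ref{phi}) gives $-\varphi\geq c\nu(x,r)L-C$ on $B(x,r)$. By (\ref{low}) we conclude that
$$\nu(x,r)\leq C\big(\varepsilon+\varepsilon^{-n}L^{-1}\big).$$
Take $\varepsilon=\varepsilon_0L^{-1/(n+1)}$. $\;\Box$

\textit{Proof of Theorem \ref{pot}:} Part (iii) is in Lemma \ref{decomp}, and (ii) follows from (\ref{bR}) and Lemma \ref{decay}. By (\ref{phi}), $-\varphi$ is a multiple of the Newton potential of $\mu$ up to a bounded function. Since $\mu(B(x,r))\leq Cr^{2n-2}$, this potential is exponentially integrable by \cite[Lemma 7.20]{gt}. The bound for $\|\varphi\|_\infty$ follows from (\ref{phi}) and
$$\nu(x,\rho)\leq C\min\big\{\rho^2\|\omega\|_\infty,\ |\log\rho|^{-1/(n+1)}\big\}.\;\;\Box$$

\section{Estimates}

In this section functions are integrated with respect to $\sigma$. The operator $\Delta=\Lambda_\omega dd^c$ is the Laplacian of the metric $\omega(\cdot,J\cdot)$. For a $1$-form $\alpha$ and a function $F$ we have $|\alpha|_\omega^2\leq\tu|\alpha|^2$, $|\alpha|^2\leq u|\alpha|_\omega^2$ and, by Stokes' theorem,
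\begin{equation}\label{parts}
\Big|\int F\Lambda_\omega d\alpha\Big|\leq\int|dF|_\omega|\alpha|_\omega .
\end{equation}
Equation (\ref{CY}) gives $c\leq u\leq C\tu^{n-1}$ and $\tu\leq Cu^{n-1}$. Let $\psi>0$ be the solution of
\begin{equation}\label{psi}
\psi-\Delta\psi=\tu .
\end{equation}

\begin{lm}\label{exp}
We have $\int e^{c\psi}\leq C$.
\end{lm}

\textit{Proof:} Let $w=\lambda(\psi/2-\varphi)$ and $F=e^w$, with $\lambda>0$ small. Since $\Delta\varphi=n-\tu-\Lambda_\omega db$, inequality (\ref{parts}) gives
$$0=\int\Delta F\geq\int F\Big(|dw|_\omega^2+\frac\lambda2(\psi+\tu-2n)-\lambda\|b\|_\infty\tu^{1/2}|dw|_\omega\Big).$$
If $\lambda\|b\|_\infty^2\leq2$, it follows that $\int F\psi\leq2n\int F$. So at least half of $\int F$ comes from the set $\{\psi\leq4n\}$. By Theorem \ref{pot},
$$\int e^{\lambda\psi/2}\leq\int F\leq2e^{2n\lambda}\int e^{-\lambda\varphi}\leq C.\;\;\Box$$

\textit{Proof of Theorem \ref{sob}:} We start with the Alexandrov--Bakelman--Pucci argument, handling the first order terms as in \cite{ctw}. In a coordinate ball of radius $R$ we have $\Delta=a^{ij}\partial_i\partial_j+a^i\partial_i$ with $\det(a^{ij})\geq c$ and $|a^i|\leq C\sum a^{jj}$. Let $f>0$ be smooth, let $\Delta v=-f$ with $v=0$ on the boundary, and put $v_*=\max v$ and $\hat v=v+v_*|x|^2/(4R^2)$. Every slope of length less than $v_*/(4R)$ is attained at an upper contact point of $\hat v$. At such points $|Dv|\leq v_*/R$, so $-a^{ij}\hat v_{ij}\leq f$ if $R$ is a small constant. Hence $|\det D^2\hat v|\leq Cf^{2n}$ there, and $v_*\leq C\|f\|_{L^{2n}}$.

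Let $\eta$ be supported in the ball. Multiplying the equation by $\eta^2/(v+v_*)$ and integrating by parts, we get $\int\eta^2f\leq2v_*\int|d\eta|_\omega^2$. Duality and a partition of unity now give
\begin{equation}\label{weak}
\|\eta\|_{L^{q_0}}^2\leq C\int(|d\eta|_\omega^2+\tu\eta^2),\qquad q_0=\frac{4n}{2n-1},
\end{equation}
for all $\eta\in\mathcal C^\infty(M)$.

To remove $\tu$, let $W=1+\psi$. By (\ref{psi}), $-\Delta W/W\geq\tu/W-1$. Multiplying by $\eta^2$ and integrating by parts, we obtain
$$\int\frac{\tu\eta^2}W+\frac12\int\eta^2|d\log W|_\omega^2\leq2\int|d\eta|_\omega^2+\int\eta^2.$$
So (\ref{weak}), applied to $\eta W^{-1/2}$, yields $\|\eta W^{-1/2}\|_{L^{q_0}}^2\leq C\int(|d\eta|_\omega^2+\eta^2)$. By Lemma \ref{exp}, $W$ is bounded in every $L^p$, and H\"older's inequality gives the Sobolev inequality. As is well known, it implies that unit balls of $\omega$ have volume at least $c$ (see \cite[Lemma 2.2]{h}). The total volume is fixed, so the diameter is bounded. $\;\Box$

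We need two results of Tosatti, Weinkove and Yau. First, by \cite[Section 3]{twy},
\begin{equation}\label{C2}
\Delta\log u\geq-A\tu-C,
\end{equation}
where $A\geq0$ depends only on bounds for the curvature and torsion of $(J,g)$, and not on $\sigma$. Second, a bound for $\sup u$ implies bounds for $\omega$ in $\mathcal C^\infty$ (\cite[Sections 4 and 5]{twy}).

Our currents act on $2$-forms. Such a current $T$ is positive if $T(\kappa)\geq0$ whenever $\kappa^{1,1}\geq0$, and closed if it vanishes on exact forms.

\begin{prp}\label{current}
Let data $(J_k,\Omega_k,\sigma_k)$ converge to $(J,\Omega,\sigma)$, and let $\omega_k$ be solutions which are not bounded in $\mathcal C^\infty$. Then there is a positive current $T$ on $(M,J)$ which is not closed and satisfies
\begin{equation}\label{T}
T(\Omega)=1,\qquad T(dd^c\eta)=0,\qquad|T(d\alpha)|^2\leq A_1T(\alpha\wedge J\alpha)
\end{equation}
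for all functions $\eta$ and $1$-forms $\alpha$. Moreover $\limsup\|b_k\|_\infty^2\geq1/A_1$. The constant $A_1$ depends only on $n$ and $A$.
\end{prp}

\textit{Proof:} We drop the index $k$ and put $K=\max\psi$. At a maximum point of $\log u-(A+1)\psi$, (\ref{psi}) and (\ref{C2}) give $\tu\leq C+(A+1)K$. Hence $u\leq C(1+K)^{n-1}e^{(A+1)K}$ on $M$. After passing to a subsequence we therefore have $K\to\infty$ and
\begin{equation}\label{size}
u+\tu\leq e^{A'K}.
\end{equation}
Here and below $A'$ denotes constants which depend only on $n$ and $A$.

Fix $q$ as in Theorem \ref{sob} and let $V(s)=\sigma(\{\psi>s\})$. Testing (\ref{psi}) with $(\psi-s)_+$ gives
$$(t-s)V(t)^{1/q}\leq C\|\tu\|_\infty V(s)^{1-1/q}\quad\hbox{for }t>s>0.$$
Stampacchia's iteration yields $K/2\leq C\|\tu\|_\infty V(K/2)^{1-2/q}$. So $V(K/2)\geq e^{-A'K}$ for large $k$. Thus there is a smooth function $f$ of $\psi$ which is supported in $\{\psi\geq K/4\}$ and satisfies $0\leq f\leq e^{A'K}$ and $\int f=1$.

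Solve $G-\Delta G=f$. Then $0<G\leq e^{A'K}$ and $\int G=1$. Moreover
$$m:=\int G\tu=\int f\psi\geq\frac K4,\qquad\int\frac{|dG|_\omega^2}G=\int(f-G)\log G\leq A'K+C\leq A_1m$$
for large $k$. Define the positive current
\begin{equation}\label{Tk}
T_k(\kappa)=\frac1m\int G\,\Lambda_\omega\kappa .
\end{equation}
The equation for $G$ and (\ref{parts}) give
$$T_k(\Omega)=1,\qquad|T_k(dd^c\eta)|\leq\frac2m\|\eta\|_\infty,$$
$$|T_k(d\alpha)|^2\leq A_1T_k(\alpha\wedge J\alpha)\leq A_1\|\alpha\|_\infty^2 .$$
A subsequence converges weakly to a positive current $T$ satisfying (\ref{T}).

Now apply $T_k$ to $\omega=\Omega+dd^c\varphi+db$. We have $T_k(\omega)=n/m\to0$. By Theorem \ref{pot}(i) and (\ref{size}), $\|\varphi\|_\infty\leq CK^{n/(n+1)}$, so $T_k(dd^c\varphi)\to0$. Therefore
\begin{equation}\label{minus}
T_k(db_k)\to-1,
\end{equation}
which gives the lower bound for $\|b_k\|_\infty$. Finally, take $b_k'$ from Theorem \ref{pot}(ii) with $\delta=1/(2\sqrt{A_1})$. A subsequence converges in $\mathcal C^1$ to a form $b'$, and (\ref{minus}) gives $T(db')\leq-1/2$. So $T$ is not closed. $\;\Box$

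\textit{Proof of Theorem \ref{circle}:} For $n=2$ solutions are unique, as observed in \cite{d}. Indeed, two solutions satisfy $\omega\wedge\omega'\geq\sigma$, with equality only where $\omega=\omega'$, and both sides have the same integral. So solutions for invariant data are invariant.

Suppose that the estimates fail. The currents (\ref{Tk}) and their limit $T$ are invariant. We will prove that $T$ is closed, contrary to Proposition \ref{current}. Let $X$ generate the action, and put $Y=JX$, $Z=\{X=0\}$ and $U=M\setminus Z$. Note that $[X,Y]=0$ and $[X,J_kX]=0$.

\textit{Step 1: on $U$ the current $T$ is tangent to the plane spanned by $X$ and $Y$.} Near a point of $U$ choose box coordinates $(\theta,s,y_1,y_2)$ with $X=\partial_\theta$ and $J_kX=\partial_s$, using the flows of these fields and a fixed transversal disc. They converge smoothly as $k\to\infty$. The kernel of $\zeta=dy_1\wedge dy_2$ is a complex line, so with the right orientation $\zeta$ is a semipositive $(1,1)$-form. Fix a cut-off function $\eta\geq0$ in the box. Define $\rho_k\in\mathcal C_0^\infty(\R^2)$ by
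$$T_k(\eta\,h(y)\,\zeta)=\int_{\R^2}h\rho_k\,dy\quad\hbox{for all bounded }h.$$
For $\alpha=h_1(y)dy_2-h_2(y)dy_1$ we have
$$\Big|\int_{\R^2}(\partial_1h_1+\partial_2h_2)\rho_k\,dy\Big|=|T_k(d(\eta\alpha))-T_k(d\eta\wedge\alpha)|\leq C\|\alpha\|_\infty.$$
Thus $\|\nabla\rho_k\|_{L^1}\leq C$, and so $\|\rho_k\|_{L^2}\leq C$.

Let $v=\log(Cu)\geq1$ and $F=\log v$. By (\ref{C2}) and (\ref{mass}),
$$\int|dF|_\omega^2=-\int(1-v^{-1})\Delta v\leq\int(A\tu+C)\leq C.$$
The Schwarz inequality and (\ref{mass}) then give $\int(F+|dF|)\leq C$. Let $F^*(y)$ be the supremum of $F(\theta,s,y)$ over the box. Since $F$ does not depend on $\theta$, we have $F^*\leq C\int(F+|\partial_sF|)\,ds$, and so $\int F^*dy\leq C$.

For $L>0$ the set $\{F^*>L\}$ therefore has area at most $C/L$. Over its complement $\tu\leq C(L)$. Since $\int G=1$, we get
$$T_k(\eta\zeta)\leq CL^{-1/2}+C(L)/m .$$
Letting $k\to\infty$ and then $L\to\infty$ gives $T(\eta\zeta)=0$. As $T$ is positive, there is an invariant Radon measure $\lambda\geq0$ on $U$ such that
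$$(\mathbf 1_UT)(\kappa)=\int_U\kappa(X,Y)\,d\lambda .$$

\textit{Step 2: $T$ is closed in $U$.} We have $dd^c\eta(X,Y)=X^2\eta+Y^2\eta$. So (\ref{T}) and the invariance of $\lambda$ give $\int_UY^2\eta\,d\lambda=0$ for $\eta\in\mathcal C_0^\infty(U)$. The flow $\Phi_t$ of $Y$ is complete on $U$. For $\eta\geq0$ the function $t\mapsto\int_U\eta\circ\Phi_t\,d\lambda$ is affine and nonnegative on $\R$, hence constant. So $\lambda$ is invariant under both flows, and for $\alpha$ supported in $U$
$$T(d\alpha)=\int_U\big(X(\alpha(Y))-Y(\alpha(X))\big)\,d\lambda=0.$$

\textit{Step 3: $T$ is closed in $M$.} The set $Z$ is a finite disjoint union of points and closed $J$-holomorphic curves. Let $T_Z=\mathbf 1_ZT$. By Step 2 we may cut $\alpha$ off to an arbitrarily small neighbourhood of $Z$ without changing $T(d\alpha)$. So (\ref{T}) gives
\begin{equation}\label{onZ}
|T(d\alpha)|^2\leq A_1T_Z(\alpha\wedge J\alpha).
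\end{equation}

Let $\rho=|X|^2$. As $\varepsilon\to0$, the forms $\chi(\rho/\varepsilon^2)d^c\rho$ tend to $0$ uniformly. Their differentials are bounded and tend pointwise to $\mathbf 1_Zdd^c\rho$. Hence $T_Z(dd^c\rho)=0$. On $Z$ the form $dd^c\rho$ is semipositive with kernel $TZ$. So $T_Z$ is a current on the curves in $Z$. By (\ref{onZ}), $T(d\alpha)$ depends only on the pull-back $\alpha|_Z$.

Let $\pi$ be an equivariant retraction of a neighbourhood onto $Z$, and put $\alpha'=\chi(\rho/\varepsilon^2)\pi^*(\alpha|_Z)$ with $\varepsilon$ small. This form is invariant and $\alpha'(X)=0$. So $\iota_Xd\alpha'=0$, and $\mathbf 1_UT$ vanishes on $d\alpha'$. Therefore
$$T(d\alpha)=T(d\alpha')=T_Z(d\alpha).$$
Taking $\alpha=d^c\eta$, we see that $T_Z$ is a harmonic distribution on each curve in $Z$. Thus it is a constant multiple of integration over that curve, and $T(d\alpha)=0$ for all $\alpha$. $\;\Box$

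\textit{Proof of Theorem \ref{near}:} The constants $A$ and $A_1$ can be fixed on a neighbourhood of the K\"ahler structure. By Theorem \ref{pot}(iii), on a smaller neighbourhood $\|b\|_\infty^2\leq1/(2A_1)$ for every $\sigma$ and every solution. Apply Proposition \ref{current}. $\;\Box$

\textit{Proof of Corollary \ref{ex}:} Uniqueness was shown above. Let $J_0$ be the $\Omega$-compatible structure given by the polar decomposition of $\Omega$ with respect to $g$. Join $J_0$ to $J$ by the path of tamed structures $J_t$ whose Cayley transform $(J_t+J_0)^{-1}(J_t-J_0)$ is linear in $t$. This path is invariant in the first case. In the second case $(J_t,\Omega)$ stays in $\mathcal U$. Put $\sigma_t=(1-t)\Omega^2+t\sigma$.

The set of $t\in[0,1]$ for which $(J_t,\Omega,\sigma_t)$ has a solution contains $0$, and it is closed by Theorem \ref{circle} or \ref{near}. It is open as in \cite{d,w}. Indeed, at a solution $\omega$ the linearisation of $a\mapsto\big((\omega+da)^-,(\omega+da)^2\big)$ is the self-dual part of $da$. Since $b^+=1$, its image consists of all self-dual forms orthogonal to $\omega$, and the remaining direction is accounted for by $\int\sigma_t=\int\Omega^2$. So the implicit function theorem applies. $\;\Box$

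\section{Blow-up}

We construct a singularity of Pogorelov type. It lies along the underlying manifold of an Inoue surface, which is foliated by holomorphic curves with no transverse invariant measure. These curves can therefore be collapsed without leaving the cohomology class of a taming form. Similar Liouville domains appear in \cite{mnw}.

\textit{Proof of Theorem \ref{false}:} Taking products with a flat torus, we may assume that $n=3$. Let $D\in SL(3,\mathbb Z)$ have characteristic polynomial $x^3-x-1$. In suitable linear coordinates $\theta=(\theta_0,\theta')\in\R\times\R^2$ we have $D\theta=(e^{2l}\theta_0,e^{-l}O\theta')$, where $l>0$ and $O$ is a rotation. Let $W$ be the quotient of $(\R^3/\mathbb Z^3)\times\R\times\R^2$ by
$$(\theta,t,y)\mapsto(D\theta,t+l,Oy).$$
The function $r=|y|$ is proper on $W$. Consider the coframe
$$\xi_0=-dt,\quad e_0=e^{-2t}d\theta_0,\qquad\xi_j=dy_j+5y_j\,dt,\quad e_j=e^td\theta_j\quad(j=1,2).$$
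The forms $\xi_0$ and $e_0$ are invariant, while $(\xi_1,\xi_2)$ and $(e_1,e_2)$ are rotated by $O$. So $J\xi_j=e_j$, $j=0,1,2$, defines an almost complex structure on $W$.

For $0<\varepsilon\leq1$ define $v\geq\varepsilon$ by
$$r^2=2v^5(v-\varepsilon).$$
It is a smooth function of $r^2$, and $v'=dv/dr=r/(v^4(6v-5\varepsilon))$. Put
$$a_\varepsilon=v^4e_0+v^{-2}(y_1e_1+y_2e_2).$$
This is a smooth $1$-form on $W$. On $\{r>0\}$ it depends smoothly on $\varepsilon\in[0,1]$.

Write $\lambda=v^4$ and $h=r/v^2$. By rotational symmetry it is enough to compute at $y=(r,0)$. There $dr=\xi_1+5r\xi_0$, and $da_\varepsilon=\sum H_{ij}\,\xi_i\wedge e_j$ with
$$H=\begin{pmatrix}5r\lambda'+2\lambda&5rh'-h&0\\ \lambda'&h'&0\\0&0&v^{-2}\end{pmatrix}.$$
This matrix is symmetric, because
$$5rh'-h=\frac{4r}{v^2}\Big(1-\frac{5(v-\varepsilon)}{6v-5\varepsilon}\Big)=\frac{4r}{v(6v-5\varepsilon)}=\lambda'.$$
Since $\lambda h^2=r^2$, its determinant is
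$$\det H=\frac hr(2\lambda h'+\lambda'h)=\frac{(\lambda h^2)'}r=2.$$
The first and last diagonal entries are positive, so $H>0$. Thus $da_\varepsilon$ is symplectic and compatible with $J$, and its volume form does not depend on $\varepsilon$. On $\{r=0\}$ we have
\begin{equation}\label{blow}
H={\rm diag}(2\varepsilon^4,\varepsilon^{-2},\varepsilon^{-2}).
\end{equation}

It remains to pass to a closed manifold. Locally $a_\varepsilon=p_0\,d\theta_0+\langle p',d\theta'\rangle$ with $p_0=v^4e^{-2t}$ and $p'=v^{-2}e^ty$. Here $(p,\theta)$ are Darboux coordinates and $r^2=p_0|p'|^2$. The derivative of $r^2$ along the Liouville field $\sum p_j\partial/\partial p_j$ equals $3r^2$. So $\{r\leq3\}$ is a compact Liouville domain.

Every closed cooriented contact manifold has a symplectic cap (\cite{ce,l}). Hence, for any fixed $\delta\in(0,1]$, the domain $(\{r\leq3\},da_\delta)$ embeds in a closed symplectic $6$-manifold $(M,\Omega)$. Extend $J$ to an $\Omega$-compatible structure on $M$, and for $0<\varepsilon\leq\delta$ put
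$$\omega_\varepsilon=\Omega+d\big(\chi(r^2)(a_\varepsilon-a_\delta)\big),\qquad\sigma_\varepsilon=\omega_\varepsilon^3 .$$
This form is compatible with $J$ outside $\{1<r<2\}$. On $\{1\leq r\leq2\}$ both $\omega_\varepsilon$ and $\Omega$ are as close as we like to the compatible form $da_0$, provided $\delta$ is small. So $\omega_\varepsilon$ is symplectic and tames $J$.

Let $J_\varepsilon$ be the $\omega_\varepsilon$-compatible structure given by the polar decomposition with respect to the metric $\omega_\varepsilon^{1,1}(\cdot,J\cdot)$. It equals $J$ outside $\{1<r<2\}$ and is uniformly close to $J$ there. Both $J_\varepsilon$ and $\sigma_\varepsilon$ are independent of $\varepsilon$ on $\{r\leq1\}$, so they extend smoothly to $\varepsilon=0$. For small $\delta$ the form $\Omega$ tames $J_\varepsilon$ for all $\varepsilon\in[0,\delta]$. Thus $\omega_\varepsilon$ solves (\ref{CY}) for the data $(J_\varepsilon,\Omega,\sigma_\varepsilon)$, and it is unbounded by (\ref{blow}). $\;\Box$

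\end{document}
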